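\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\supp}{supp}

\title{Smooth Reversed Flows for the\\ Stationary Prandtl Equations}
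\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct reversed-flow solutions of the stationary Prandtl equations that are $C^\infty$ up to the boundary. They take prescribed inflow data outside arbitrarily small neighborhoods of the two boundary points where the velocity changes sign. The construction works near every smooth reversed flow, on an interval of any length, and needs no orthogonality condition on the data. Iyer and Masmoudi obtained any fixed finite number of derivatives near the Falkner--Skan profiles, for non-resonant lengths, by a finite-dimensional correction of the data. For their model equation we prove that such a correction cannot in general produce infinitely many derivatives, and neither can a correction supported away from the two points.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

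\subsection{Setup and Main Results for the Airy Equation}

A parabolic equation whose direction of time reverses across a curve usually has singular solutions, even when its data are smooth. The model is the Airy equation
\begin{equation}\label{airy}
\rho\Omega_t-\Omega_{\rho\rho}=G\ \text{ in }(0,1)\times\R,\qquad
\Omega|_{t=0,\,\rho>0}=\Xi_L,\qquad \Omega|_{t=1,\,\rho<0}=\Xi_R .
\end{equation}
The singularities sit at the \emph{turning points} $(0,0)$ and $(1,0)$. Dalibard, Marbach and Rax \cite{DMR} found that one derivative in $t$ costs two orthogonality conditions. For each finite $k_*$, Iyer and Masmoudi \cite[Theorem 1.2]{IM} obtained a solution in $H^{k_*}_tH^1_\rho$ by adding to the data a combination of $4k_*$ fixed functions. Their main theorem carries this over to the Prandtl system. The present paper treats $k_*=\infty$.

We write $\cS$ for the class of functions that are smooth up to the boundary and decay, with all derivatives, faster than any power of the vertical variable.

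\begin{theorem}\label{thm:airy}
\emph{(a)} Let $G,\Xi_L,\Xi_R\in\cS$ and $\delta>0$. There is a solution $\Omega\in\cS([0,1]\times\R)$ of $\rho\Omega_t-\Omega_{\rho\rho}=G$ with $\Omega(0,\rho)=\Xi_L(\rho)$ for $\rho\ge\delta$ and $\Omega(1,\rho)=\Xi_R(\rho)$ for $\rho\le-\delta$.

\emph{(b)} Let $\Omega\in\cS([0,1]\times\R)$ solve \eqref{airy} with $G=0$. If $\Xi_L(\rho)=O(\exp(-c|\rho|^{-3/2}))$ as $\rho\to0$, for some $c>0$, then $\Xi_L\equiv0$. If $\Xi_R$ also obeys this bound, then $\Omega\equiv0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $G=0$ and $\widehat\cP=C_c^\infty(0,\infty)\times C_c^\infty(-\infty,0)$. Call a datum regular if \eqref{airy} has a solution in $\bigcap_kH^k_tH^1_\rho$. The only regular element of $\widehat\cP$ is zero. If $E$ is any finite-dimensional space of data, the $\Xi\in\widehat\cP$ for which $\Xi+E$ contains a regular datum form a space of dimension at most $\dim E$.
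\end{corollary}

A correction that yields smooth solutions must therefore reach the turning points and range over an infinite-dimensional space. By part (a), it can be confined to any neighborhood of those points.

\subsection{Setup and Main Results for Prandtl}

Let $L=x_1-x_0>0$ and $Q=[x_0,x_1]\times[0,\infty)$. Given a smooth outer flow $u_E>0$, put $p'=-u_Eu_E'$ and consider
\begin{equation}\label{prandtl}
uu_x+vu_y-u_{yy}=-p',\qquad u_x+v_y=0,\qquad u|_{y=0}=v|_{y=0}=0,\qquad u|_{y=\infty}=u_E .
\end{equation}
The stream function is $\psi=\int_0^yu$, and $v=-\psi_x$.

\begin{definition}
A \emph{smooth reversed flow} is a solution of \eqref{prandtl} with $u-u_E\in\cS(Q)$ for which there is a smooth function $\Lambda>0$ on $[x_0,x_1]$ such that
\[
u<0\ \text{ for }0<y<\Lambda(x),\qquad u>0\ \text{ for }y>\Lambda(x),\qquad u_y(x,0)<0<u_y(x,\Lambda(x)).
\]
\end{definition}

The classical examples \cite{St,Ha} are the reversed Falkner--Skan flows. Here $x_0>0$, $\beta<0$, $n=\beta/(2-\beta)$, and
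\begin{equation}\label{FS}
\begin{gathered}
u=x^nf'(\eta),\qquad \eta=\sqrt{(n+1)/2}\;y\,x^{(n-1)/2},\qquad f'''+ff''+\beta(1-f'^2)=0,\\
f(0)=f'(0)=0,\qquad f''(0)<0,\qquad |f'|<1,\qquad 1-f'\in\cS .
\end{gathered}
\end{equation}

Fix a smooth reversed flow $\bar u$, and let $y_i=\Lambda(x_i)$. Fluid enters through $\{x_0\}\times(y_0,\infty)$ and $\{x_1\}\times(0,y_1)$. For $0<\delta<\frac12\min(y_0,y_1)$, set
\[
\cP_\delta=\{F=(F_L,F_R)\in\cS\times\cS:\ \supp F_L\subset[y_0+\delta,\infty),\ \supp F_R\subset[\delta,y_1-\delta]\}.
\]
For functions of $y$ or of $(x,y)$, we use the norms $\|g\|_k=\max_{|\alpha|\le k}\sup(1+y)^k|\p^\alpha g|$. Our main result is the following.

\begin{theorem}[Smooth existence]\label{thm:main}
Let $\bar u$ be any smooth reversed flow, on an interval of any length, and let $\delta$ be as above. There is $\eps_*>0$ such that every $F\in\cP_\delta$ with $\|F\|_4\le\eps_*$ gives rise to a smooth reversed flow $u$, with the same outer flow and the following properties.
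\begin{itemize}
\item[(i)] The data are attained exactly outside the windows $|y-y_i|<\delta$:
\[
(u-\bar u)(x_0,y)=F_L(y)\ \text{ for }y\ge y_0+\delta,\qquad (u-\bar u)(x_1,y)=F_R(y)\ \text{ for }y\le y_1-\delta .
\]
\item[(ii)] The correction inside the windows is smoothing. For every $k$ and $i=0,1$,
\[
\|(u-\bar u)(x_i,\cdot)\|_{C^k([y_i-\delta,\,y_i+\delta])}\le C(k,\bar u,\delta)\,\|F\|_4 .
\]
\item[(iii)] For every $k$ there is $m=m(k)$ such that $\|u-\bar u\|_k\le C\|F\|_m$, where $C$ depends only on $k,\bar u,\delta$ and an upper bound for $\|F\|_m$.
\end{itemize}
\end{theorem}

For (i) and (iii), the vanishing of $F$ in the windows is no restriction: one multiplies $F$ by a cutoff and applies the theorem with $\delta/2$. We compare the result with \cite[Theorems 1.4 and 1.5]{IM}.
\begin{itemize}
\item Those theorems give $k_*<\infty$ tangential derivatives, with a correction that depends on $k_*$. Here one correction and one smallness condition give all derivatives.
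\item Their free datum lies in a space $\bar\cP_{k_*}$ cut out by the $2k_*$ orthogonality conditions of \eqref{airy}. By Corollary \ref{cor}, $\bigcap_{k_*}\bar\cP_{k_*}=\{0\}$, so no nonzero datum is covered for all $k_*$. Here there is no orthogonality condition.
\item Their background is a Falkner--Skan flow, and $L$ avoids a set of resonant lengths. Here the background and the length are arbitrary.
\end{itemize}
The data in \cite{IM} are posed on $\omega_g=\bar u_y\p_y((u-\bar u)/\bar u_y)$, whereas we prescribe the velocity itself. Our correction is not finite-dimensional, and we do not track the constants as $L\to0$. We prove the necessity of an infinite-dimensional correction only for \eqref{airy}.

We do not assert uniqueness for general backgrounds. For the backgrounds of \cite{IM}, we supply it as a complement.

\begin{proposition}\label{prop:unique}
Let $\bar u$ be given by \eqref{FS}, and let $L>0$. There is $\eps_1>0$ such that two smooth reversed flows in the ball $\|u-\bar u\|_2\le\eps_1$ coincide if they have the same inflow sides and the same horizontal velocity on them.
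\end{proposition}

\subsection{Related Literature}

For $u>0$, the system \eqref{prandtl} is an evolution in $x$. Its theory goes back to Oleinik \cite{OS}. Higher regularity was proved in \cite{GI,WZ}, and separation in \cite{DM}.

Linear forward-backward equations were studied by Baouendi and Grisvard \cite{BG} and by Pagani \cite{Pa}. Dalibard, Marbach and Rax \cite{DMR,DMR2} identified the orthogonality conditions and the singular profiles, which have degrees $\frac12+3k$. The same singularity limits the regularity of kinetic Fokker--Planck equations to $C^{1/2}$ at the grazing set; see Kim and Weidner \cite{KW}.

For reversed Prandtl flows, Iyer and Masmoudi proved stability estimates in \cite{IM22} and gave the construction described above in \cite{IM}. The later version of \cite{DMR} solves \eqref{prandtl} near a general reversed flow, in a thin region around $\{u=0\}$. It obtains $H^{5/3}_xH^1_y\cap H^1_xH^3_y$ solutions for data in a manifold of codimension three. These works are the closest to ours. Using $u$ as the vertical variable near the interface is Crocco's transformation, which \cite{DMR} applied to this problem. The division into Crocco and von Mises regions appears in \cite{IM22}. A constant-coefficient rigidity lemma in \cite[Section 2.2]{IM} is the forerunner of Lemma \ref{lem:uc}. Our proofs do not use the estimates of these papers.

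\subsection{Overview of Strategy for Theorem \ref{thm:main}}

\paragraph{\textsc{One Chart}} We regard the profile at each $x$ as a curve in the $(\psi,u)$ plane and, as is usual for geometric flows, write it as a graph over the background curve. This turns \eqref{prandtl} into one scalar equation with a fixed interface and no loss of derivatives.

\paragraph{\textsc{Transparent Windows}} We attach an auxiliary strip so as to form a cylinder, and let the solution pass freely between the two strips near the turning points. These points become interior points, where no singularity forms. The correction of the data is whatever enters through the windows.

\paragraph{\textsc{Finitely Many Controls}} The linearized problem on the cylinder is Fredholm. Following a standard device of control theory, we remove its cokernel by forcing terms in the auxiliary strip. Backward uniqueness on a half-line shows that this is always possible. The same forcing terms satisfy two scalar constraints, which fix the outer velocity and the vertical position of the left profile.

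\section{Results on the Airy Equation}

\subsection{Smooth Solutions}

\begin{proof}[Proof of Theorem \ref{thm:airy}(a)]
After subtracting $(1-t)\Xi_L+t\Xi_R$, with the data extended to $\cS(\R)$, we may assume that the data vanish. Extend $G$ to $\cS(\T\times\R)$, where $\T=\R/2\mathbb Z$. Let $I=(0,1)$ and $I'=(1,2)$. Superscripts will show from which half a trace is taken. Fix a smooth $\chi_0:\R\to[0,1]$ equal to $1$ for $\rho\le\delta/2$ and to $0$ for $\rho\ge\delta$, and put $\chi_1(\rho)=\chi_0(-\rho)$. We solve the equation on both halves with
\begin{equation}\label{window0}
\Omega^I(i)=\chi_i\,\Omega^{I'}(i),\qquad i=0,1 .
\end{equation}

Let $\varphi$ be compactly supported and smooth on each closed half, with $\varphi^{I'}(i)=\chi_i\varphi^I(i)$. Put $g=-\rho\varphi_t-\varphi_{\rho\rho}$ on each half. Then
\[
\iint g\varphi=\iint\varphi_\rho^2+\frac12\sum_{i=0,1}\int|\rho|(1-\chi_i^2)|\varphi^I(i)|^2 .
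\]
For $\rho\ge\delta$, the function $\varphi$ has no jump in $0<t<2$ and vanishes at $t=2$. If $\theta(\rho)$ vanishes for $\rho\le\delta$ and equals $1$ for large $\rho$, then
\[
\iint g\,t\theta^2\varphi=\iint\Big(\tfrac12\rho\theta^2\varphi^2+t\theta^2\varphi_\rho^2+2t\theta\theta'\varphi\varphi_\rho\Big).
\]
The symmetry $(t,\rho)\mapsto(1-t,-\rho)$ gives a similar identity for $\rho\le-\delta$. These identities and Poincar\'e's inequality on the remaining bounded interval give $\|\varphi\|_{L^2H^1}\lesssim\|g\|_{L^2H^{-1}}$. By Hahn--Banach there is $\Omega\in L^2H^1$ with $\iint\Omega g=\iint G\varphi$ for all such $\varphi$. This is the weak form of the equation together with \eqref{window0}.

The equation holds in distributions off the slits $\{0\}\times[\delta/2,\infty)$ and $\{1\}\times(-\infty,-\delta/2]$. Since $\rho\p_t-\p_\rho^2$ is hypoelliptic \cite{Ho}, $\Omega$ is smooth off the slits, and in particular near both turning points. In $(0,2)\times(0,\infty)$ the equation is forward parabolic, so $\Omega$ is smooth up to $t=2$. Its initial value $\chi_0\Omega(2,\cdot)$ is then smooth, so it is also smooth up to $t=0$. The region $\rho<0$ is symmetric.

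Rescaled local parabolic estimates show that each $\p_t^k\Omega$ grows at most polynomially in $\rho$. For large $\rho$ it solves an equation for the operator $\p_t-\rho^{-1}\p_\rho^2$, with rapidly decaying source and initial value. The maximum principle, with barriers $Ce^{Ct}\rho^{-N}$, gives rapid decay. The equation and interpolation give the decay of the $\rho$-derivatives. Hence $\Omega\in\cS([0,1]\times\R)$, and \eqref{window0} gives the boundary values.
\end{proof}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:airy}(b)]
For $\lambda>0$, let $M(t,\lambda)=\int_\R\rho\,\Omega(t,\rho)\Ai(\lambda\rho)\,d\rho$. Since $\Ai''(z)=z\Ai(z)$, we have $M_t=\lambda^3M$. As $\Ai$ is bounded, $|M(0,\lambda)|\le Ce^{-\lambda^3}$. For $-1<\nu<-\frac34$, the integrals
\[
\int_0^\infty\lambda^\nu\Ai(\lambda)\,d\lambda=\mathfrak m(\nu):=\frac{\Gamma(\nu+1)}{3^{\nu/3+1}\Gamma(\nu/3+1)},\qquad
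\int_0^\infty\lambda^\nu\Ai(-\lambda)\,d\lambda=2\cos\frac{\pi\nu}3\,\mathfrak m(\nu)
\]
converge absolutely. The first formula is \cite[9.10.17]{NIST}. The second follows by rotating contours in $\Ai(-z)=\sum_\pm e^{\pm i\pi/3}\Ai(e^{\pm i\pi/3}z)$. Fubini's theorem gives
\[
\int_0^\infty\lambda^\nu M(0,\lambda)\,d\lambda=\mathfrak m(\nu)\Big[\int_0^\infty\rho^{-\nu}\Xi_L\,d\rho-2\cos\frac{\pi\nu}3\int_0^\infty\rho^{-\nu}\Omega(0,-\rho)\,d\rho\Big].
\]
The smooth function $\Omega(0,\cdot)$ vanishes to infinite order at $0$ from the right, hence also from the left. The identity therefore extends analytically to $\operatorname{Re}\nu>-1$. At $\nu=3k+\frac32$ the cosine vanishes, and we get
\begin{equation}\label{moments}
\Big|\int_0^\infty\rho^{-3k-3/2}\,\Xi_L\,d\rho\Big|\le\frac{C\,\Gamma(k+\frac56)}{\mathfrak m(3k+\frac32)}\le\frac{C^{k+1}}{k!}.
\end{equation}
By hypothesis, $\Theta(z)=\int_0^\infty\cos(z\rho^{-3/2})\rho^{-3/2}\Xi_L\,d\rho$ is holomorphic for $|\operatorname{Im}z|<c$. By \eqref{moments}, its Taylor series defines an entire function of exponential type zero. Such a function is constant if it is bounded on $\R$, by Bernstein's inequality. On $\R$, $\Theta$ is the cosine transform of an integrable function of $\rho^{-3/2}$, so it tends to zero. Thus $\Theta=0$ and $\Xi_L=0$.

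The same argument applies to $\Xi_R$. If both data vanish, multiplying the equation by $\Omega$ gives $\Omega_\rho=0$, so $\Omega=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For a regular datum in $\widehat\cP$, the solution is smooth by the equation, and its $t$-derivatives are bounded. The last paragraph of the proof of (a) shows that it lies in $\cS$, so it vanishes by (b). Consequently the space of pairs $(\Xi,e)\in\widehat\cP\times E$ with $\Xi+e$ regular projects injectively into $E$.
\end{proof}

\section{The Prandtl Equations near a Reversed Flow}

From now on, constants may depend on $\bar u$ and $\delta$. The vertical velocity is no longer needed, and $v$ will denote a generic function. We call a quantity \emph{controlled} if it satisfies a bound of the kind in Theorem \ref{thm:main}(iii).

\subsection{The $(x,s)$ Coordinates}

Fix $b\in C^\infty[0,\infty)$ with $b=-s$ near $0$, $b=s-1$ near $1$, $b=1$ for large $s$, and no other zeros. Take $s_0\in(0,\frac14)$ small and $R$ large. There is a smooth change of variable $y=\bar Y(x,s)$, with $\bar J:=\bar Y_s>0$, $\bar Y(x,0)=0$ and $\bar Y(x,1)=\Lambda(x)$, such that $(\bar\Psi,\bar U)=(\bar\psi,\bar u)(x,\bar Y)$ satisfies
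\[
\bar U=b\ \text{ where }\operatorname{dist}(s,\{0,1\})\le2s_0,\qquad \bar\Psi=s\ \text{ for }s\ge R .
\]
Indeed, the implicit function theorem defines an increasing $\bar Y$ near these three intervals, and the three images are disjoint and ordered. One fills the two gaps locally in $x$ and patches with a partition of unity in $x$. We may assume that $b'=\pm1$ on the first two intervals and $b=1$ on the third. Note that $\bar U-u_E\in\cS$.

For any change of variable $y=Y(x,s)$ with $J=Y_s>0$, the Prandtl equations for $(\Psi,U)=(\psi,u)(x,Y)$ read
\begin{equation}\label{param}
U_x\Psi_s-U_s\Psi_x=(U_s/J)_s-p'J,\qquad \Psi_s=JU .
\end{equation}
Conversely, suppose that $(\Psi,U,J)$ is a smooth solution of \eqref{param}, with $J$ bounded below by a positive constant and $\Psi=U=0$ at $s=0$. Then $Y=\int_0^sJ$ gives a solution of the Prandtl equations and the wall conditions.

\subsection{The Unknowns $h$ and $q$}

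Let $Z=\{s:\operatorname{dist}(s,\{0,1\})\le s_0\}$. Choose smooth $\theta_1,\theta_2$ with values in $[0,1]$. We take $\theta_1=1$ on $[0,R]$ and $\theta_1=0$ on $[R+1,\infty)$. We take $\theta_2=0$ on $Z$ and $\theta_2=1$ where $\operatorname{dist}(s,\{0,1\})\ge2s_0$. Set $w=(1+s)^{-1}$ and $\kappa=bw$. Our ansatz is
\begin{equation}\label{ansatz}
\Psi=\bar\Psi-\theta_1\bar U_sh,\qquad U=\bar U\sqrt{1+2\theta_2h/\bar U^2},\qquad h=\int_0^s\kappa q .
\end{equation}
For fixed $x$, the Jacobian of $(s,h)\mapsto(\Psi,U)$ is $\Delta=U_h\Psi_s-\Psi_hU_s$. This expression is the same for partial and total $s$-derivatives. At $h=0$ it equals $\bar\Delta=\theta_2\bar J+\theta_1\bar U_s^2$, which has a positive lower bound.

\begin{lemma}\label{lem:chart}
For small $|h|$ and $|q|$, the quantity $J=\Psi_s/U$ is a smooth function of $(x,s,h,q)$ with a positive lower bound. Equation \eqref{param} is equivalent to
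\begin{equation}\label{heq}
h_x=w\cF[q],\qquad \cF[q]=A(x,s,h,q)\,q_s+A_1(x,s,h,q)\,q+A_2(x,s,h)\,h .
\end{equation}
The functions $A,A_1$ are bounded with all derivatives, $A\ge c>0$, and $A_2$ decays rapidly in $s$ with all derivatives. On $Z$, $A_2=0$ and $A,A_1$ do not depend on $h$.
\end{lemma}

\begin{proof}
Let $s\ne0,1$. The left side of the first equation in \eqref{param} is $\Delta h_x$ plus a function of $(x,s,h,h_s)$. The quantity $U_s/J=UU_s/\Psi_s$ is a function of the same variables, and its derivative with respect to $h_s$ is $U\Delta/\Psi_s^2=\Delta/(UJ^2)$. Since $h_s=\kappa q$, we obtain
\[
h_x=w\big(Aq_s+B(x,s,h,q)\big),\qquad A=\frac b{UJ^2}.
\]
The background is a solution, so $B(x,s,0,0)=0$. Define $A_2h=B|_{q=0}$ and $A_1q=B-B|_{q=0}$.

On $Z$ we have $U=b$, $\Psi=\bar\Psi-b'h$ and $\Delta=1$. There \eqref{param} becomes
\begin{equation}\label{crocco}
J=\bar J-b'wq,\qquad h_x=b'\bar\Psi_x+b'(1/J)_s-p'J .
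\end{equation}
The right-hand sides are smooth across $s=0,1$ and do not contain $h$. For $s\ge R+1$ we have $\Psi=s$ and $J=\Delta=1/U$. With $H=U^2/2=\bar H+h$, equation \eqref{param} is the von Mises equation $H_x=UH_{ss}-p'$. Equivalently,
\begin{equation}\label{vm}
h_x=Uh_{ss}+\frac{2\bar H_{ss}}{U+\bar U}\,h .
\end{equation}
This gives the stated behavior at infinity.
\end{proof}

Let $V=H^1(0,\infty)$. For $P\in L^2$, define $\cD P\in V'$ by
\[
\langle\cD P,\varphi\rangle=-\int wP\,(\varphi/w)_s=-\int P(\varphi_s+w\varphi).
\]
For $P\in H^1$ this means $\cD P=P_s-wP+P(0)\delta_0$. Since $h(x,0)=0$, equation \eqref{heq} is equivalent to
\begin{equation}\label{qeq}
bq_x=\cD\cF[q]\quad\text{in }V'.
\end{equation}

\subsection{Data on the Sides}\label{sec:data}

Fix $x$. Let $g(y)$ satisfy $g(0)=g'(0)=0$ and $g'\in\cS$, with $\|g'\|_2$ small. The map $(s,h)\mapsto(\Psi,U)$ is invertible on a neighborhood of fixed size of each point $(s',0)$. So the value of $(\bar\psi+g,\bar u+g')$ at $y=\bar Y(x,s')$ has coordinates $(S(s'),\hat h(s'))$. These are smooth functions of $s',g,g'$, and they equal $(s',0)$ wherever $g=g'=0$. For large $s'$,
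\[
S=s'+g,\qquad 2\hat h=(\bar U(s')+g')^2-\bar U(s'+g)^2 .
\]
Thus $S$ is a diffeomorphism of $[0,\infty)$, and the perturbed profile is the graph of $h=\hat h\circ S^{-1}\in\cS$. For $k\ge2$ we have $\|h\|_k\le C\|g'\|_k$, where $C$ depends on an upper bound for $\|g'\|_k$.

We apply this at $x_0$ to $g_0=\int_0^yF_L$, and at $x_1$ to $g_1=\theta_3\int_0^yF_R$. Here $\theta_3(y)$ is a cutoff equal to $1$ for $y\le y_1-\delta$ and to $0$ for $y\ge y_1-\delta/2$. Call the resulting graphs $h_0$ and $h_1$. Fix $0<\sigma<s_0/2$ so small that
\[
\bar Y(x_1,2\sigma)<\delta,\qquad |\bar Y(x_i,1\pm2\sigma)-y_i|<\delta/2 .
\]
The functions $\gamma_i=h_i'/\kappa$ satisfy
\begin{equation}\label{gamma}
\supp\gamma_0\subset[1+2\sigma,\infty),\quad \supp\gamma_1\subset[2\sigma,1-2\sigma],\quad \int\kappa\gamma_0=0,\quad\|\gamma_i\|_{H^3}\lesssim\|F\|_4,
\end{equation}
and all their Schwartz seminorms are controlled. We will solve \eqref{qeq} with
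\begin{gather}
q(x_0,s)=\gamma_0(s)\ \text{ for }s\ge1+2\sigma,\qquad q(x_1,s)=\gamma_1(s)\ \text{ for }s\le1-2\sigma,\label{qdata}\\
\int_0^\infty\kappa q(x_0,s)\,ds=0,\qquad \int_0^{1+2\sigma}(J-\bar J)(x_0,s)\,ds=0 .\label{constraints}
\end{gather}

These conditions give $h(x_i,\cdot)=h_i$ on the two intervals in \eqref{qdata}. At $x_0$ this uses the first constraint. So the solution and the data trace out the same curves in the $(\psi,u)$ plane there. Along both curves, $dy=d\psi/u$. The heights agree at $(x_1,2\sigma)$, since $q(x_1,\cdot)=0$ on $[0,2\sigma]$. They agree at $(x_0,1+2\sigma)$ by the second constraint. Hence
\begin{equation}\label{attained}
(\psi-\bar\psi)(x_0,y)=g_0\ \text{ for }y\ge\bar Y(x_0,1+2\sigma),\qquad(\psi-\bar\psi)(x_1,y)=g_1\ \text{ for }y\le\bar Y(x_1,1-2\sigma).
\end{equation}
This implies Theorem \ref{thm:main}(i).

\subsection{Function Spaces}

Let $\T=\R/2L\mathbb Z$, $I=(x_0,x_1)$ and $I'=(x_1,x_0+2L)$. Extend $A,A_1,A_2$ smoothly to $x\in\T$, by a Seeley extension in $x$ blended with the constants $1,0,0$. This preserves the properties listed in Lemma \ref{lem:chart}. Let $a,a_1,a_2$ be the values at $h=q=0$, and put
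\[
\cF'[q]=aq_s+a_1q+a_2h,\qquad \cL q=bq_x-\cD\cF'[q].
\]
Since $\|h\|_{L^\infty}\lesssim\||b|^{1/2}q\|_{L^2}$, for each $x$ we have
\begin{equation}\label{garding}
-\langle\cD\cF'[v],v\rangle\ge c\|v\|_V^2-C\|v\|_{L^2}^2 .
\end{equation}
The restriction $V\to L^2(0,3)$ is compact, and $v\mapsto bv$ is injective. So for every $\epsilon>0$,
\begin{equation}\label{ehrling}
\|v\|_{L^2(0,3)}\le\epsilon\|v\|_V+C_\epsilon\|bv\|_{V'} .
\end{equation}
The two inequalities imply
\begin{equation}\label{lower}
\langle\cD\cF'[v],v\rangle\le C\int|b|v^2\qquad\text{if }\supp v\subset[0,1].
\end{equation}

For an interval $K$, let $\cE(K)=\{v\in L^2(K;V):bv_x\in L^2(K;V')\}$. The next lemma is essentially due to \cite{BG}. We include a proof by a dilation argument of the type used in \cite{Be}.

\begin{lemma}\label{lem:trace}
The map $v\mapsto|b|^{1/2}v$ is bounded from $\cE(K)$ to $C(\bar K;L^2)$, and $\frac d{dx}\int bv^2=2\langle bv_x,v\rangle$.
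\end{lemma}

\begin{proof}
By reflection, cutoff and mollification in $x$, it is enough to prove the bound for $v\in C^1_c(\R;V)$. We may also localize in $s$. If $b$ has one sign on the support, the stated identity gives the bound. Otherwise we may assume that $b=z:=s-1$ on the support.

On $L^2((0,\infty),z\,dz)$, let $Tv(z)=v(z)-v(2z)$. Then $\|Tv\|\ge\frac12\|v\|$ and $T^*g(z)=g(z)-\frac14g(z/2)$. The function $T^*Tv$ vanishes at $z=0$, so its extension by zero has $V$-norm at most $C\|v\|_V$. Integrating $\frac d{dx}\|Tv\|^2=2\langle bv_x,T^*Tv\rangle$ gives the bound for $z>0$. The side $z<0$ is symmetric.
\end{proof}

Choose smooth $\chi_0,\chi_1$ with values in $[0,1]$ such that
\[
\chi_0=1\text{ on }[0,1+\sigma],\quad\chi_0=0\text{ on }[1+2\sigma,\infty),\qquad \chi_1=0\text{ on }[0,1-2\sigma],\quad\chi_1=1\text{ on }[1-\sigma,\infty).
\]
In the spaces below, $x$-derivatives are taken separately on $I$ and $I'$.
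\begin{itemize}
\item $\cE$ consists of the $q\in\cE(I)\times\cE(I')$ that satisfy the window conditions
\begin{equation}\label{window}
q^I(x_i)=\chi_i\,q^{I'}(x_i),\qquad i=0,1 .
\end{equation}
\item $\cW=H^1_xL^2_s\cap L^2_xH^2_s$ on each half. On each half it embeds in $C_xH^1_s$ and in the H\"older space $C^{1/4,1/2}_{x,s}$.
\item $X=\{q:q,q_s\in\cW\}=H^1_xH^1_s\cap L^2_xH^3_s$, and $\cX=X\cap\cE$.
\item $\cY$ consists of the $P\in\cW$ with two properties. For $|s-1|\le\sigma$, $P$ has no jump at $x_0$ or $x_1$. For $s\le\sigma$, it has no jump at $x_0$, and $P^I(x_1)=0$.
\item $\cC=C_c^\infty(I'\times(0,\infty))\subset\cY$ is the space of controls.
\end{itemize}

\section{Resolution of the Constraints}

The linearizations of the two constraints in \eqref{constraints} are
\[
\ell_1(q)=\int_0^\infty\kappa\,q^I(x_0,s)\,ds,\qquad \ell_2(q)=\int_0^{1+2\sigma}\omega(s)\,q^I(x_0,s)\,ds .
\]
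Here $\omega=J_q+\kappa\int_s^{1+2\sigma}J_h$, evaluated at $x=x_0$ and $h=q=0$. This function is smooth, and $\omega(1)=-\frac12$ by \eqref{crocco}. The functional $\ell_1$ is continuous on $\cE$, and $\ell_2$ is continuous on $\cX$.

\begin{proposition}\label{prop:linear}
There are a finite-dimensional space $\cC_0\subset\cC$ and a bounded linear map $(P,G,\mu)\mapsto(q,e)$ from $\cY\times\cY\times\R$ to $\cX\times\cC_0$ such that
\[
\cL q=\cD P+G+e,\qquad \ell_1(q)=0,\qquad\ell_2(q)=\mu .
\]
\end{proposition}

We prove this through a sequence of lemmas.

\subsection{Solvability in the Energy Space}

\begin{lemma}\label{lem:fredholm}
The operator $\cL:\cE\to L^2(\T;V')$ is Fredholm.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:trace} and \eqref{window}, every $q\in\cE$ satisfies
\begin{equation}\label{dissip}
2\int_{I\cup I'}\langle bq_x,q\rangle=\sum_{i=0,1}\int|b|(1-\chi_i^2)|q^{I'}(x_i)|^2\ge0 .
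\end{equation}
With \eqref{garding}, this shows that $\cL+M$ is injective for large $M$. For surjectivity, consider test functions $\varphi$ that are $H^1_xV$ on each half and satisfy $\varphi^{I'}(x_i)=\chi_i\varphi^I(x_i)$. The same computation gives $-\iint b\varphi\varphi_x\ge0$. Hence the formal adjoint obeys $\|\varphi\|_{L^2V}\lesssim\|(\cL^*+M)\varphi\|_{L^2V'}$. Hahn--Banach gives a weak solution in $L^2V$ for every source in $L^2V'$. The equation puts it in $\cE(I)\times\cE(I')$, and integration by parts gives \eqref{window}. So $\cL+M$ is invertible for large $M$.

Now take any $M\ge0$, and let $g=(\cL+M)q$. Let $\zeta(s)$ vanish on $[0,2]$ and equal $1$ on $[3,\infty)$. On $(x_0,x_0+2L)$, the function $\zeta q$ has no jump and starts from zero. Testing with $e^{-Kx}\zeta^2q$ gives
\[
\frac K2\iint e^{-Kx}b\zeta^2q^2\le\int e^{-Kx}\big(\langle g,\zeta^2q\rangle+C\|q\|_{L^2_s}^2\big)\,dx,
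\]
with $C$ independent of $K$. For large $K$, the left side absorbs the part of the last term that comes from $s\ge3$. Together with \eqref{garding}, \eqref{dissip} and the equation, this yields
\begin{equation}\label{apriori}
\|q\|_\cE\le C_M\big(\|(\cL+M)q\|_{L^2V'}+\|q\|_{L^2(\{s<3\})}\big).
\end{equation}
The restriction $\cE\to L^2(\{s<3\})$ is compact, by \eqref{ehrling} and the Aubin--Lions lemma. Thus $\cL+M$ has closed range and finite-dimensional kernel for every $M\ge0$. The index is constant along a continuous path of semi-Fredholm operators, so $\cL$ has index zero.
\end{proof}

We use two theorems of Escauriaza, Seregin and \v Sver\'ak \cite[Sections 4 and 5]{ESS}, for functions of one space variable. Let $\vartheta$ be smooth on $[0,\tau_0]\times[0,\infty)$, with $|\vartheta_\tau+\vartheta_{\xi\xi}|\le C(|\vartheta|+|\vartheta_\xi|)$. No boundary condition is imposed at $\xi=0$.
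\begin{itemize}
\item[(U1)] If $\vartheta$ vanishes to infinite order at a point $(0,\xi_0)$ with $\xi_0>0$, then $\vartheta(0,\cdot)=0$.
\item[(U2)] If $\vartheta(0,\cdot)=0$ and $|\vartheta|\le Ce^{C\xi^2}$, then $\vartheta=0$.
\end{itemize}

\begin{lemma}\label{lem:uc}
Let $w\vartheta\in L^2((0,L)\times(1,\infty))$, and suppose that $\vartheta_t+\alpha\vartheta_{ss}+\alpha_1\vartheta_s+\alpha_2\vartheta=0$ in distributions. On each set $s\ge s_1>1$, assume that the coefficients are bounded with all derivatives, that $\alpha\ge c>0$, and that $\alpha-\alpha_\infty(t)\in\cS$. Then $\vartheta$ is smooth on $[0,L)\times(1,\infty)$. If $\vartheta(0,\cdot)$ vanishes on an interval, then $\vartheta=0$.
\end{lemma}

\begin{proof}
The equation evolves toward $t=0$. Interior parabolic estimates therefore give smoothness up to $t=0$. They also give $|\vartheta|\lesssim1+s$ on $[0,t_0]\times[s_1,\infty)$, for $t_0<L$ and $s_1>1$. Set
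\[
\tau=\int_0^t\alpha_\infty,\qquad \xi=\int_{s_1}^s(\alpha_\infty/\alpha)^{1/2}.
\]
The derivative $\xi_t$ is bounded, because the integrand minus $1$ lies in $\cS$. In these variables $\vartheta$ satisfies the differential inequality above. By the equation, it vanishes to infinite order on the given interval at $t=0$. Apply (U1) and (U2), and let $s_1\downarrow1$ and $t_0\uparrow L$.
\end{proof}

For $s\neq0,1$, the linearization of \eqref{heq} is the local equation $h_x=\mathcal Th$, where
\[
\mathcal Th=w\big(a(h_s/\kappa)_s+a_1h_s/\kappa+a_2h\big).
\]
Its leading coefficient is $a/b$, which equals $\bar U$ for $x\in I$ and large $s$. On $I\times(1,\infty)$, the coefficients of $\mathcal T$ and of its formal adjoint $\mathcal T^*$ satisfy the hypotheses of Lemma \ref{lem:uc}.

\begin{lemma}\label{lem:control}
There is a finite-dimensional space $\cC_1\subset\cC$ such that $(q,e)\mapsto(\cL q-e,\ell_1(q))$ maps $\cE\times\cC_1$ onto $L^2(\T;V')\times\R$.
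\end{lemma}

\begin{proof}
By Lemma \ref{lem:fredholm}, the range of $(\cL,\ell_1)$ is closed and has finite codimension. It therefore suffices to show that $(\varphi,\lambda)\in L^2V\times\R$ vanishes if it annihilates both this range and $\cC\times\{0\}$. The second condition says that $\varphi=0$ on $I'$. Put $\phi=\varphi/w$. The first condition then gives
\begin{equation}\label{annih}
\int_I\int_0^\infty\big(\kappa q_x\phi+w\cF'[q]\phi_s\big)+\lambda\ell_1(q)=0 .
\end{equation}
This holds for all $q\in H^1(I;V)$ with $q(x_0,s)=0$ for $s\ge1+\sigma$ and $q(x_1,s)=0$ for $s\le1-\sigma$. Indeed, the even reflection in $x$ of such a $q$ belongs to $\cE$.

\emph{Step 1.} Take $q=h_s/\kappa$, where $h\in C_c^\infty(\bar I\times(1,\infty))$ vanishes on $\{x_0\}\times[1+\sigma,\infty)$. Then $\ell_1(q)=0$, and \eqref{annih} becomes $\iint(h_x-\mathcal Th)\phi_s=0$. Thus $\vartheta=\phi_s$ solves $\vartheta_x+\mathcal T^*\vartheta=0$ on $I\times(1,\infty)$, and it is smooth up to $x=x_0$. Since $h(x_0,\cdot)$ is arbitrary in $C_c^\infty(1,1+\sigma)$, we get $\vartheta(x_0,\cdot)=0$ on that interval. Lemma \ref{lem:uc} shows that $\phi=\phi(x)$ for $s>1$.

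\emph{Step 2.} Take a smooth $q$ supported in $\bar I\times(1,1+\sigma)$. Then $\cF'[q]=0$ for $s<1$, while $\phi_s=0$ for $s>1$. With $m(x)=\int\kappa q\,ds$, we get $\int_I\phi m'+\lambda m(x_0)=0$. Here $m$ is an arbitrary smooth function. The choice $m=1$ gives $\lambda=0$, and then $\phi=0$ for $s>1$.

\emph{Step 3.} Now $\varphi$ is supported in $s\le1$. Test functions with compact support in $x$ show that $\langle b\varphi_x,v\rangle=-\langle\cD\cF'[v],\varphi\rangle$ for $v\in V$. In particular $\varphi\in\cE(I)$. Since $q(x_0,\cdot)$ is free on $[0,1]$, we also get $b\varphi(x_0)=0$. By Lemma \ref{lem:trace} and \eqref{lower},
\[
\frac12\frac d{dx}\int|b|\varphi^2=\langle\cD\cF'[\varphi],\varphi\rangle\le C\int|b|\varphi^2 .
\]
Gronwall's inequality gives $\varphi=0$.
\end{proof}

\subsection{One Tangential Derivative}\label{sec:onederiv}

We treat the two degenerate lines together. For the line $s=1$, let $\mathbb I=\T$. For the line $s=0$, let $\mathbb I=(x_1-2L,\infty)$; we cut the circle at $x_1$ and extend the unknowns and sources by zero to $x>x_1$. In both cases, let $\zeta(s)$ equal $1$ within distance $\sigma/2$ of the line and be supported within distance $3\sigma/4$. By \eqref{window}, $q\in\cE$ implies $\zeta q\in\cE(\mathbb I)$, with no jumps. Likewise $P\in\cY$ implies $\zeta P\in H^1(\mathbb I;L^2)$.

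Suppose that $v\in\cE(\mathbb I)$ is supported in $\mathbb I\times\supp\zeta$ and, in the second case, vanishes for large $x$. Then $\int_{\mathbb I}\langle bv_x,v\rangle\ge0$. In the first case this integral is zero, and in the second we have $b\le0$ on the support. Suppose also that $bv_x=\cD(\alpha v_s+\alpha_1v)+g$, with $\alpha,\alpha_1$ bounded and $\alpha\ge c>0$. Testing with $v$ and using \eqref{ehrling} gives
\begin{equation}\label{line}
\|v\|_{L^2V}\lesssim\|g\|_{L^2V'}+\|bv\|_{L^2V'} .
\end{equation}
We will apply this to the difference quotients $D_\tau v=(v(x+\tau)-v(x))/\tau$, with $\tau>0$. They satisfy $\|bD_\tau v\|_{L^2V'}\le\|bv_x\|_{L^2V'}$.

\begin{lemma}\label{lem:reg}
If $q\in\cE$ and $\cL q=\cD P+G$ with $P,G\in\cY$, then $q\in\cX$ and
\[
\|q\|_X\lesssim\|q\|_\cE+\|P\|_\cW+\|G\|_\cW .
\]
\end{lemma}

\begin{proof}
Write the equation as $bq_x-aq_{ss}=G_1$. Then $G_1\in L^2L^2$, and $G_1\in L^2H^1$ wherever $q\in L^2H^2$. Away from $s=0,1$ we use the local $L^2$ theory of parabolic equations \cite{LSU}, which is uniform as $s\to\infty$. For $j=0,1$, a source in $L^2H^j$ gives a solution in $H^1H^j\cap L^2H^{j+2}$. This holds away from the initial time and up to the final time. It also holds up to the initial time if the initial value is locally in $H^{j+1}$.

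For $s>1$, the evolution runs from $x_0$ to $x_0+2L$, and $q$ has no jump in between. Taking $j=0$ and then $j=1$ shows that the final value is locally in $H^2$. By \eqref{window}, so is the initial value. Hence $q$ satisfies the $X$ bound on every set $s\ge s_1>1$. The same argument applies on compact subsets of $0<s<1$, where the evolution runs from $x_1$ down to $x_1-2L$.

Near a degenerate line we have $a_2=0$. There $v=\zeta q$ solves $bv_x=\cD(av_s+a_1v)+g$ on $\mathbb I$, with
\[
g=\zeta\cD P+\zeta G-\zeta'(aq_s+a_1q)-\cD(a\zeta'q).
\]
The bound already proved on $\supp\zeta'$ gives $g\in H^1(\mathbb I;V')$. By \eqref{line}, $\|D_\tau v\|_{L^2V}\lesssim\|g\|_{H^1V'}+\|q\|_\cE$. Thus $v\in H^1V$. Using $aq_{ss}=bq_x-G_1$ twice gives $q\in L^2H^3$ near the line.
\end{proof}

\subsection{The Position of the Left Profile}

\begin{lemma}\label{lem:shift}
There is $(q,e)\in\cX\times\cC$ with $\cL q=e$, $\ell_1(q)=0$ and $\ell_2(q)\ne0$.
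\end{lemma}

\begin{proof}
Fix a nonzero function $0\le\varsigma\in C_c^\infty(0,\infty)$, and set
\[
\Phi(t,z)=\int_\R\int_0^\infty\varsigma(\lambda)\,e^{-\lambda t}e^{i(z\xi-\xi^3/(3\lambda))}\,d\lambda\,d\xi .
\]
Integration by parts in $\lambda$ shows that $\Phi$ is a Schwartz function on $\{t\ge-2\}$. It is real, it solves $z\Phi_t=\Phi_{zz}$, and $\int\Phi(0,z)\,dz=2\pi\int\varsigma\ne0$.

Let $a_0=a(x_0,1)$. Let $\theta(t)$ vanish for $t\le-2$ and equal $1$ for $t\ge-1$. Let $\zeta_0(x,s)$ equal $1$ near $(x_0,1)$ and be supported in $|x-x_0|<L/2$, $|s-1|<\sigma$. For small $r>0$, define
\[
q_r=r^{-1}\zeta_0\,\theta(t)\Phi(t,z),\qquad t=a_0(x-x_0)/r^3,\qquad z=(s-1)/r .
\]
Then $q_r\in\cX$, $\ell_1(q_r)=O(r)$, and $\ell_2(q_r)\to\omega(1)\int\Phi(0,z)\,dz\ne0$. Let $h_r=\int_0^s\kappa q_r$. A computation gives $\cL q_r=e_r+\cD P_r+G_r$, where
\begin{gather*}
e_r=a_0r^{-3}\zeta_0\,z\theta'\Phi\in\cC,\qquad G_r=2a_0w^2q_r+O(r^\infty),\\
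P_r=(a_0-a)\p_sq_r+(a_0w-a_1)q_r-a_2h_r .
\end{gather*}
The $O(r^\infty)$ terms are those containing derivatives of $\zeta_0$. We have $|a-a_0|\lesssim r(|t|+|z|)$ and $dx\,ds=a_0^{-1}r^4\,dt\,dz$. Each $\p_x$ costs $r^{-3}$, and each $\p_s$ costs $r^{-1}$. Hence $P_r,G_r\in\cY$ have norm $O(r)$ in $L^2$ and $O(r^{-2})$ in $\cW$.

By Lemmas \ref{lem:control} and \ref{lem:reg}, there is $(\tilde q_r,\tilde e_r)\in\cX\times\cC_1$ with
\[
\cL\tilde q_r=\cD P_r+G_r+\tilde e_r,\qquad\ell_1(\tilde q_r)=\ell_1(q_r),\qquad\|\tilde q_r\|_\cE\lesssim r,\qquad\|\tilde q_r\|_X\lesssim r^{-2}.
\]
Split the integral defining $\ell_2$ at $|b|=r^3$. Lemma \ref{lem:trace} and the embedding $X\subset L^\infty$ give
\[
|\ell_2(\tilde q_r)|\lesssim|\log r|^{1/2}\|\tilde q_r\|_\cE+r^3\|\tilde q_r\|_X\to0 .
\]
So $(q_r-\tilde q_r,\,e_r-\tilde e_r)$ has the required properties for small $r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
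The surjection of Hilbert spaces in Lemma \ref{lem:control} has a bounded right inverse. Apply it to $(\cD P+G,0)$. By Lemma \ref{lem:reg}, the result is bounded in $\cX\times\cC_1$. Then add the multiple of the pair from Lemma \ref{lem:shift} that makes $\ell_2(q)=\mu$.
\end{proof}

\section{Proof of the Main Result}

\subsection{Construction and Smoothness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\eps=\|F\|_4$.

\emph{Step 1: a solution in $X$.} Define
\[
q^\sharp=\frac{x_1-x}L\gamma_0+\frac{x-x_0}L\gamma_1\ \text{ on }I,\qquad q^\sharp=0\ \text{ on }I'.
\]
By \eqref{gamma}, $\|q^\sharp\|_X\lesssim\eps$ and $\ell_1(q^\sharp)=\ell_2(q^\sharp)=0$. Let $N(q)=\cF[q]-\cF'[q]$. For $q,\hat q$ small in $X$, we claim that
\begin{equation}\label{quad}
\|N(q)-N(\hat q)\|_\cW\lesssim(\|q\|_X+\|\hat q\|_X)\|q-\hat q\|_X .
\end{equation}
Indeed, $\|q\|_X$ bounds both $q$ and $h$ in the algebra
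\[
\{g:\ g,g_s\in L^\infty,\ \ g_x,g_{ss}\in L^2_xL^\infty_s\}.
\]
Smooth functions with bounded derivatives act on this algebra in a locally Lipschitz way, and its elements multiply $\cW$ into itself. The claim follows from $q_s,q,w\in\cW$ and
\[
N(q)=(A-a)q_s+(A_1-a_1)q+\big[w^{-1}(A_2-a_2)h\big]w .
\]

We seek $q=q^\sharp+\tilde q$, where $(\tilde q,e)\in\cX\times\cC_0$ is the image under Proposition \ref{prop:linear} of
\[
P=N(q)+\cF'[q^\sharp],\qquad G=-bq^\sharp_x,\qquad \mu=\ell_2(q)-\int_0^{1+2\sigma}(J-\bar J)^I(x_0,s)\,ds .
\]
Within distance $\sigma$ of the degenerate lines, $q^\sharp$ and $\cF'[q^\sharp]$ vanish. There $N(q)$ is a smooth function of $(x,s,\tilde q,\tilde q_s)$ that vanishes when $\tilde q=\tilde q_s=0$. Hence $P,G\in\cY$. The number $\mu$ obeys a quadratic estimate like \eqref{quad}. For small $\eps_*$, the contraction principle gives a fixed point with $\|q\|_X+|e|\lesssim\eps$. It satisfies
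\begin{equation}\label{nonlin}
bq_x=\cD\cF[q]+e,\qquad q^I(x_i)=\chi_iq^{I'}(x_i)+\gamma_i,
\end{equation}
together with \eqref{constraints}. Since $e=0$ on $I$, both \eqref{qeq} and \eqref{qdata} hold there. No further smallness is needed for the higher derivatives. As $\cC_0$ is a fixed finite-dimensional space, $\|e\|_{C^k}\le C_k\eps$ for every $k$.

\emph{Step 2: away from the degenerate lines.} For $s\ne0,1$, equation \eqref{nonlin} has the form
\[
bq_x-Aq_{ss}=B_1(x,s,h,q,q_s)+e,\qquad h_s=\kappa q,\qquad h_x=w\cF[q]+\int_0^swe,
\]
where $B_1$ is smooth and vanishes at $h=q=q_s=0$. The functions $h,q,q_s$ are $O(\eps)$ in $C^{1/4,1/2}$. Interior Schauder estimates \cite{LSU} give $q\in C^{1+1/4,\,2+1/2}$ locally. The last two equations then improve $h$, and we iterate.

This gives local bounds $C_k\eps$ for the derivatives of every order $k$, up to the final time and uniformly as $s\to\infty$. The argument applies wherever $q$ has no jump, and $h$ either has no jump or does not enter the equation. In particular, it applies on
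\[
(x_0,x_1]\times(1,\infty),\qquad(x_0,x_0+2L]\times(1,1+s_0),\qquad[x_1-2L,x_1)\times(0,1).
\]
It also applies on $\mathbb I\times\supp\zeta'$ for both lines of Section \ref{sec:onederiv}. At the wall, the extension by zero is still a solution, because $q^I(x_1,s)=0$ for $s\le\sigma$.

\emph{Step 3: the degenerate lines.} Let $v=\zeta q$ on $\mathbb I$. Since $h$ does not enter the coefficients on $Z$,
\begin{equation}\label{localeq}
bv_x=\cD\big(A(x,s,v)v_s+A_1(x,s,v)v\big)+\tilde e .
\end{equation}
Here $\tilde e=\zeta e$ outside $\supp\zeta'$. By Step 2, $\tilde e$ is smooth and $\|\tilde e\|_{C^k}\le C_k\eps$. We prove by induction that
\begin{equation}\label{induction}
\|v\|_{H^k(\mathbb I;V)}\le C_k\eps .
\end{equation}
Step 1 gives this for $k=1$, and it also gives $v_s\in L^\infty$.

Assume \eqref{induction} for some $k\ge1$, and let $z=\p_x^kv$. Then
\[
bz_x=\cD(Az_s+\tilde Az+R_k)+\p_x^k\tilde e,\qquad \tilde A=A_qv_s+A_1+A_{1,q}v\in L^\infty .
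\]
Each term of $R_k$ is a smooth function of $(x,s,v)$ times a nonempty product of factors $\p_x^jv$ and $\p_x^jv_s$ with $j<k$. At most one factor is of the second kind. The space $H^1_xV$ is an algebra, and it multiplies $H^1_xL^2_s$ into itself. Hence $\|R_k\|_{H^1L^2}\lesssim_k\eps$, and the equation gives $\|bz_x\|_{L^2V'}\lesssim_k\eps$.

Apply \eqref{line} to $D_\tau z$, with the translated coefficients $A(x+\tau)$ and $\tilde A(x+\tau)$. We obtain
\[
\|D_\tau z\|_{L^2V}\lesssim_k\eps+\|(D_\tau A)z_s\|_{L^2}+\|(D_\tau\tilde A)z\|_{L^2}.
\]
We have $|D_\tau A|\lesssim1+|D_\tau v|$ and $|D_\tau\tilde A|\lesssim1+|D_\tau v|+|D_\tau v_s|$. So the last two terms are at most $C(1+\|D_\tau v\|_{L^\infty V})\|z\|_{L^2V}$. Since $k\ge1$ and $\p_x^kD_\tau v=D_\tau z$, interpolation in $x$ gives, for any $\epsilon'>0$,
\[
\|D_\tau v\|_{L^\infty V}\le\epsilon'\|D_\tau z\|_{L^2V}+C_{k,\epsilon'}\|v\|_{H^1V}.
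\]
Taking $\epsilon'$ small, we find $\|D_\tau z\|_{L^2V}\lesssim_k\eps$ uniformly in $\tau$. This proves \eqref{induction} for $k+1$.

For the vertical derivatives, let $P=Av_s+A_1v$. By \eqref{localeq},
\[
P_s=wP+bv_x-\tilde e,\qquad v_s=(P-A_1v)/A .
\]
The first equation gives $P\in\bigcap_kH^k_xH^1_s$. If $v,P\in\bigcap_kH^k_xH^j_s$ for some $j\ge1$, the two equations give the same for $j+1$. Thus $v$ is smooth, with $\|v\|_{C^k}\le C_k\eps$.

\emph{Step 4: the inflow sides and infinity.} By Steps 2 and 3, the functions $\chi_iq^{I'}(x_i)$ are smooth, and
\begin{equation}\label{windowbound}
\|q^I(x_i)-\gamma_i\|_{C^k[0,\infty)}\le C_k\eps .
\end{equation}
So the initial values on both inflow sides are smooth. We can now repeat Step 2 with Schauder estimates up to the initial time. It follows that $q\in C^\infty(\bar I\times[0,\infty))$, with all $C^k$ norms controlled.

For $s\ge R+1$, regard \eqref{vm} as a linear equation for the bounded function $h$. Its coefficients have bounded derivatives, and its initial value is $h_0\in\cS$. The maximum principle, with barriers $Ce^{Kx}(1+s)^{-j}$, shows that $\sup(1+s)^j|h|$ is controlled for every $j$. Schauder estimates on unit strips give the same for all derivatives of $h$.

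\emph{Step 5: return to $(x,y)$.} All Schwartz seminorms of $U-\bar U$ and $J-\bar J$ are controlled. So are the $C^k$ norms of $Y-\bar Y$, where $Y=\int_0^sJ$. By Lemma \ref{lem:chart}, the formula $u(x,Y)=U$ defines a solution of \eqref{prandtl} with $u-u_E\in\cS(Q)$. It has the sign of $b$, and $u_y=b'/J$ at $s=0,1$. Thus it is a smooth reversed flow.

Property (i) follows from \eqref{attained}. Property (iii) follows from
\[
(u-\bar u)(x,Y)=(U-\bar U)+\bar u(x,\bar Y)-\bar u(x,Y).
\]
On the parts of the windows covered by \eqref{attained}, $u-\bar u$ equals $0$ at $x_0$ and $\theta_3'\int F_R$ at $x_1$. On the remaining parts $\gamma_i=0$, and \eqref{windowbound} applies. This proves (ii).
\end{proof}

\subsection{Uniqueness near the Falkner--Skan Profiles}

We divide by a positive solution of the linearized equation and use a standard $L^1$ inequality of Kato type. Let $\bar u$ be given by \eqref{FS}.

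To first order, a graph $h$ changes $u^2/2$ at fixed $(x,\psi)$ by $W=\bar\Delta h/\bar J$. For $s\ne0,1$, the equation $h_x=\mathcal Th$ is therefore equivalent to the linearized von Mises equation. In the variables $(x,y)$, this equation is
\begin{equation}\label{linvm}
\bar uW_x-\bar\psi_xW_y=\bar u\,(W_y/\bar u)_y+(\bar u_{yy}/\bar u)W .
\end{equation}
Adding a constant to $\psi$ corresponds to the solution $W=-\bar u_y$, that is, to $h_\circ=-\bar U_s/\bar\Delta$.

\begin{lemma}\label{lem:positive}
There is a smooth solution $h_*$ of $\p_xh_*=\mathcal Th_*$ on $\bar I\times[0,\infty)$ that lies between two positive constants and satisfies $q_*:=\p_sh_*/\kappa\in\cS$. Moreover, $h_\circ/h_*$ is monotone in $s$ on $(1,\infty)$.
\end{lemma}

\begin{proof}
Let $E=\exp\int_0^\eta f$. From \eqref{FS},
\[
(Ef'')'=-\beta(1-f'^2)E>0,\qquad(Ef''')'=(2\beta-1)f'f''E .
\]
By the first identity, $f''$ has a single zero $\eta_c$, and $f'$ has a single positive zero $\eta_0>\eta_c$. It also gives $f''\ge c/E$ on $[\eta_0,\infty)$. By the second identity, the minimum of $Ef'''$ on $[0,\eta_0]$ is at $\eta_c$, where $f'''=-\beta(1-f'^2)>0$. Beyond $\eta_0$, $Ef'''$ decreases. Since $f''\to0$, it follows that $f'''<0$ for large $\eta$.

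For $W=W(\eta)$, equation \eqref{linvm} becomes
\begin{equation}\label{ode}
(EW'/f')'=-Ef'''W/f'^2 .
\end{equation}
Where $f''\ne0$, put $W=f''r$ and $m=Ef''^2$. Then \eqref{ode} takes the form
\begin{equation}\label{odesys}
r'=f'k/m,\qquad k'=(1-2\beta)mr .
\end{equation}
This system is regular at $0$ and $\eta_0$. So the values of $(r,k)$ at $\eta_0$ determine a smooth solution on $[0,\infty)$.

The solution with $(r,k)(\eta_0)=(0,1)$ has $W>0$ and $W'<0$ just to the left of $\eta_0$. By \eqref{ode} and $f'''>0$, these signs persist on $(0,\eta_0)$. Thus $W>0$ on $[0,\eta_0)$. For large $K$, the solution $W_*$ with $(r,k)(\eta_0)=(1,K)$ is therefore positive on $[0,\eta_0]$. By \eqref{odesys}, $r=W_*/f''$ increases on $[\eta_0,\infty)$, so $W_*\ge c/E$ there.

Since $f\to\infty$ and $f'''\in\cS$, integrating \eqref{ode} gives $|W_*'(\eta)|\le\epsilon(\eta)(1+\sup_{[0,\eta]}W_*)$ for large $\eta$, with $\epsilon$ rapidly decaying. Hence $W_*$ is bounded and $W_*'\in\cS$. Suppose that $W_*(\infty)=0$. By \eqref{ode}, $EW_*'/f'$ is eventually increasing. It must stay negative, so it is bounded. This gives $W_*=o(1/E)$, a contradiction.

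Set $h_*=\bar JW_*/\bar\Delta$. On $Z$, this is $r$ times a function of $x$, so \eqref{odesys} shows that $q_*$ is smooth. For $s>1$, $h_\circ/h_*$ is $-1/r$ times a positive function of $x$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Suppose that $q\in\cE(I)$ solves $\cL q=0$ with $\ell_1(q)=0$. Suppose also that $q(x_1)=0$ on $(0,1)$ and $q(x_0)=\lambda\,\p_sh_\circ/\kappa$ on $(1,\infty)$, for some $\lambda\in\R$. Then $q=0$ and $\lambda=0$.
\end{lemma}

\begin{proof}
Testing with $w$ shows that $h(x,\infty)=0$ for all $x$. Hence $h=\lambda h_\circ$ on $\{x_0\}\times(1,\infty)$. Let
\[
\varrho=h/h_*,\qquad z=\varrho_s/\kappa=(qh_*-q_*h)/h_*^2 .
\]
The equations for $h$ and $h_*$ give $\varrho_x=w(az_s+\tilde az)$, where $\tilde a=a_1+2a\p_sh_*/h_*$ is bounded. Since $\varrho(x,0)=0$, we have $z\in\cE(I)$ and $bz_x=\cD(az_s+\tilde az)$. By Lemma \ref{lem:positive}, after changing the sign of $q$ if necessary, $z(x_0)\le0$ on $(1,\infty)$.

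Let $S_\epsilon(t)=\epsilon S(t/\epsilon)$, where $S$ is smooth and convex, $S=0$ for $t\le0$, and $S'=1$ for $t\ge1$. The approximation used in Lemma \ref{lem:trace} justifies testing with $wS_\epsilon'(z)$. This gives
\[
\frac d{dx}\int\kappa S_\epsilon(z)=-\int wS_\epsilon''(z)\,z_s(az_s+\tilde az)\le C\int_{\{0<z<\epsilon\}}w|z| .
\]
Letting $\epsilon\to0$, we find $\int\kappa z_+(x_1)\le\int\kappa z_+(x_0)\le0$. Since $z(x_1)=0$ on $(0,1)$, it follows that $z(x_1)\le0$ on $(1,\infty)$. So $\varrho(x_1,\cdot)$ is monotone on $(1,\infty)$ and vanishes at both ends. Thus $h(x_1,\cdot)=0$.

Lemma \ref{lem:uc}, with $t=x_1-x$, now gives $h=0$ for $s>1$. In particular $\lambda=0$. Finally, \eqref{lower} and Gronwall's inequality, starting from $x_1$, give $q=0$ for $s<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Suppose that $u_j\ne\hat u_j$ have the same inflow data, and that both tend to $\bar u$ in $\|\cdot\|_2$. By Section \ref{sec:data}, they have the form \eqref{ansatz}, with solutions $q_j,\hat q_j$ of \eqref{qeq} on which $\ell_1$ vanishes. Both $q_j$ and $\hat q_j$ tend to zero in $L^\infty V$. On $Z$ this follows from \eqref{crocco} and $J=b'/u_y$. The difference $v_j=q_j-\hat q_j$ therefore satisfies
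\[
\|\cL v_j\|_{L^2V'}\lesssim\|N(q_j)-N(\hat q_j)\|_{L^2}=o(1)\|v_j\|_{L^2V}.
\]

On the right inflow side, $v_j=0$. On the left one, the stream functions differ by a constant $\lambda_j\to0$. If a curve is translated by $\tau$ in the $\psi$ direction, its graph moves according to $\p_\tau h=-U_s/\Delta$. So $\p_\tau q=-\kappa^{-1}(U_s/\Delta)_s$. This vanishes on $Z$, depends smoothly on $(h,h_s,h_{ss})$ elsewhere, and equals $-(\bar H_{ss}+h_{ss})/w$ for large $s$. Hence
\[
\|v_j(x_0)-\lambda_j\p_sh_\circ/\kappa\|_{L^2(1,\infty)}=o(1)|\lambda_j| .
\]

Repeat the proof of \eqref{apriori} on $I$, keeping the inflow boundary terms. It gives
\[
\|v_j\|_{\cE(I)}\lesssim\nu_j:=\|v_j\|_{L^2(\{s<3\})}+|\lambda_j| .
\]
In particular $\nu_j>0$. A subsequence of $(v_j,\lambda_j)/\nu_j$ converges weakly in $\cE(I)\times\R$. The limit is nonzero by compactness, and it satisfies the hypotheses of Lemma \ref{lem:kernel}. This is a contradiction.
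\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} M. S. Baouendi and P. Grisvard, \emph{Sur une \'equation d'\'evolution changeant de type}, J. Funct. Anal. 2 (1968), 352--367.
\bibitem{Be} R. Beals, \emph{Indefinite Sturm--Liouville problems and half-range completeness}, J. Differential Equations 56 (1985), 391--407.
\bibitem{DMR} A.-L. Dalibard, F. Marbach and J. Rax, \emph{Linear and nonlinear parabolic forward-backward problems}, arXiv:2203.11067.
\bibitem{DMR2} A.-L. Dalibard, F. Marbach and J. Rax, \emph{Nonlinear forward-backward problems}, arXiv:2510.01732.
\bibitem{DM} A.-L. Dalibard and N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. IH\'ES 130 (2019), 187--297.
\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, \emph{$L_{3,\infty}$-solutions of the Navier--Stokes equations and backward uniqueness}, Russian Math. Surveys 58 (2003), 211--250.
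\bibitem{GI} Y. Guo and S. Iyer, \emph{Regularity and expansion for steady Prandtl equations}, Comm. Math. Phys. 382 (2021), 1403--1447.
\bibitem{Ha} S. P. Hastings, \emph{Reversed flow solutions of the Falkner--Skan equation}, SIAM J. Appl. Math. 22 (1972), 329--334.
\bibitem{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.
\bibitem{IM22} S. Iyer and N. Masmoudi, \emph{Reversal in the stationary Prandtl equations}, arXiv:2203.02845.
\bibitem{IM} S. Iyer and N. Masmoudi, \emph{Higher regularity theory for a mixed-type parabolic equation}, arXiv:2212.08735.
\bibitem{KW} K. Kim and M. Weidner, \emph{Sharp regularity near the grazing set for kinetic Fokker--Planck equations}, arXiv:2603.04121.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968, Chapters III and IV.
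\bibitem{NIST} \emph{NIST Digital Library of Mathematical Functions}, Chapter 9.
\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.
\bibitem{Pa} C. D. Pagani, \emph{On forward-backward parabolic equations in bounded domains}, Boll. Un. Mat. Ital. B (5) 13 (1976), 336--354.
\bibitem{St} K. Stewartson, \emph{Further solutions of the Falkner--Skan equation}, Proc. Cambridge Philos. Soc. 50 (1954), 454--465.
\bibitem{WZ} Y. Wang and Z. Zhang, \emph{Global $C^\infty$ regularity of the steady Prandtl equation with favorable pressure gradient}, Ann. Inst. H. Poincar\'e C 38 (2021), 1989--2004.
\end{thebibliography}

\end{document}
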